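\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{question}[Th]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\ov}{\overline}

\begin{document}

\title{\bf Quasiisometries and bilipschitz diffeomorphisms\\ of contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-15mm}

\noindent{\small{\bf Abstract.}
We show that a quasiisometry between Hadamard manifolds of pinched negative curvature is at a finite distance from a bilipschitz diffeomorphism. No group action is assumed, and dimension $4$ is allowed. In dimensions $\ge5$ the same holds for all uniformly contractible manifolds of bounded geometry and finite asymptotic dimension. As consequences, quasisymmetric maps of the boundary of the complex hyperbolic plane have bilipschitz extensions, and every bilipschitz embedding of a separated net of $\R^n$ into $\R^n$, $n\ge 2$, extends to a bilipschitz homeomorphism.}

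\medskip
\noindent{\small{\bf Mathematics Subject Classification (2020).} 53C20, 20F65, 30L10, 57R10, 57R67.}

\medskip
\noindent{\small{\bf Key words.} Hadamard manifold, quasiisometry, bilipschitz diffeomorphism, asymptotic dimension, separated net.}

\section{Introduction}

The quasiconformal extension theorem of Tukia and V\"ais\"al\"a \cite{TV} implies that each quasiisometry of real hyperbolic space can be moved a bounded amount so as to become a bilipschitz homeomorphism. Xie \cite{X} proved this for quasiisometries between universal covers of compact negatively curved manifolds of dimension $\ne4$. Lukyanenko \cite{L} treated a class of Gromov hyperbolic manifolds with self-similar tilings, again in dimension $\ne 4$, for quasiisometries fixing a distinguished boundary point. For Hadamard surfaces of pinched negative curvature, Benoist and Hulin \cite{BH} obtained quasiconformal diffeomorphisms by means of harmonic maps.

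Our first result removes both the compact quotients and the restriction on dimension from Xie's theorem. It also gives a diffeomorphism, with uniform constants.

\begin{Th}\label{main}
Let $H_1,H_2$ be Hadamard manifolds of dimension $n\ge2$ with sectional curvature in $[-\lambda^2,-1]$, and let $f:H_1\to H_2$ be an $(L,A)$-quasiisometry. Then there is a $\Lambda$-bilipschitz $C^\infty$ diffeomorphism $G:H_1\to H_2$ with $d(f,G)\le\Lambda$, where $\Lambda$ depends only on $n,\lambda,L,A$.
\end{Th}

The following consequence includes the case $n=2$, which is excluded in \cite{X} and \cite{L}.

\begin{Cor}\label{ch}
For $n\ge2$, each quasisymmetric homeomorphism of the unit sphere of $\C^n$, with its Carnot metric, is the boundary map of a bilipschitz (hence quasiconformal) diffeomorphism of the complex hyperbolic space $B^n_\C$.
\end{Cor}

In high dimensions we need no assumption on the sign of the curvature.

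\begin{Th}\label{main2}
Let $X,Y$ be uniformly contractible Riemannian $n$-manifolds of bounded geometry and finite asymptotic dimension, $n\ge5$. Then every quasiisometry $X\to Y$ is at a finite distance from a bilipschitz $C^\infty$ diffeomorphism.
\end{Th}

Theorem \ref{main2} applies to universal covers of closed aspherical Riemannian manifolds whose fundamental groups have finite asymptotic dimension. By \cite{HP} it also applies to simply connected solvable Lie groups, and so to symmetric spaces of noncompact type of any rank. Under its hypotheses, the existence of a \emph{homeomorphism} near the quasiisometry is the bounded rigidity theorem of Chang--Ferry--Yu \cite{CFY} and Guentner--Tessera--Yu \cite{GTY}. That theorem gives no control of the homeomorphism on small scales, and this control is what we add. Attie has proposed a surgery theory for the bilipschitz classification problem \cite{At2}; he states there that a uniformly contractible $n$-manifold of bounded geometry with a surjective coarse equivalence to $\R^n$, $n\ge5$, is bilipschitz diffeomorphic to $\R^n$. High-dimensional quasiconformal extension results are also announced in his report \cite{At1}. We do not use these two works.

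Xie asked whether his theorem holds for $\R^n$. A short separate argument answers this in all dimensions.

\begin{Th}\label{main3}
Every quasiisometry of $\R^n$ is at a finite distance from a bilipschitz homeomorphism, which can be taken to be a diffeomorphism if $n\ne4$.
\end{Th}

\begin{Cor}\label{nets}
Let $X,Y$ be manifolds of dimension $n\ge2$ as in Theorem \ref{main} or Theorem \ref{main2}, or let $X=Y=\R^n$. Then every bilipschitz embedding of a separated net of $X$ into $Y$ extends to a bilipschitz homeomorphism $X\to Y$.
\end{Cor}

For $\R^n$ this solves a problem of Alestalo, Trotsenko and V\"ais\"al\"a \cite{ATV}. The planar case is due to Dymond and Kalu\v za \cite{DK1}, who also obtain polynomial bounds; see also \cite{DK2}.

Theorems \ref{main} and \ref{main2} are proved on the plan of \cite{TV} and \cite{X}. One first finds a homeomorphism $F$ such that $F$ and $F^{-1}$ are uniformly continuous. One then improves $F$ on the members of a finitely colored cover, one color at a time, using compactness to reduce to finitely many local models. We also take from these papers the idea of letting $F$ preserve the geodesics issuing from a boundary point, and from \cite{TV} the idea of reaching dimension $4$ through approximation in dimension $3$. Three further arguments are needed. Finiteness of the groups $\pi_i(\Top/\mathrm O)$, used through the pigeonhole principle, makes smoothing uniform. In dimension $4$ we smooth $F$ on a sequence of hypersurfaces and interpolate by a uniform version of Cerf's theorem. Without negative curvature, we obtain $F$ from a large scale analogue of the Edwards--Kirby theorem, which we deduce from bounded surgery.

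Section \ref{s2} collects definitions and classical results. We construct $F$ in Section \ref{s3} and smooth it in Sections \ref{s4} and \ref{s5}, which proves Theorem \ref{main}. Theorem \ref{main2} is proved in Section \ref{s6}, and Theorem \ref{main3} and Corollary \ref{nets} in Section \ref{s7}. Section \ref{s8} records what is left open.

\section{Preliminaries}\label{s2}

\noindent{\bf Maps and spaces}

A map $f:X\to Y$ is an \emph{$(L,A)$-quasiisometry} if
$$d(x,y)/L-A\le d(fx,fy)\le L\,d(x,y)+A$$
for all $x,y$, and each point of $Y$ is within $A$ of $f(X)$. We write $d(f,g)=\sup_x d(fx,gx)$, and $N_s(E)$, $\ov N_s(E)$ for the open and closed $s$-neighborhoods of a set $E$. A \emph{separated net} is a subset whose points are uniformly separated and whose $s$-neighborhood is the whole space for some $s$. We put $Q_t=(-t,t)^m\subset\R^m$.

A homeomorphism is \emph{uniform} if it and its inverse are uniformly continuous. As in \cite{TV2}, a family of embeddings is \emph{solid} if its closure under locally uniform convergence is compact and consists of embeddings. By the Arzel\`a--Ascoli theorem, this holds for a pointwise bounded family if its members and their inverses have a common modulus of continuity. We often use a standard consequence of degree theory: if embeddings $g_j$ of an open set $O$ into a manifold of the same dimension converge to an embedding $g$, then each compact subset of $g(O)$ eventually lies in $g_j(O)$, and $g_j^{-1}\to g^{-1}$ uniformly on it.

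A space is \emph{uniformly contractible} if for each $r$ there is $R$ such that every ball $B(x,r)$ contracts in $B(x,R)$. It has \emph{asymptotic dimension} at most $q$ if for each $s$ it is covered by $q+1$ families of uniformly bounded sets, with distinct members of one family more than $s$ apart.

\medskip
\noindent{\bf Bounded geometry}

A Riemannian manifold has \emph{bounded geometry} if it is complete, its sectional curvature is bounded, and its injectivity radius is positive. Running the Ricci flow for a short time gives a bilipschitz equivalent metric of bounded geometry for which every covariant derivative of the curvature is bounded \cite{Sh,CGT}. Pinched negative curvature is preserved \cite{K}, and all the new bounds depend only on the old ones and the dimension. Our results are unaffected by this change, so {\bf we always assume that it has been made}, rescaling and enlarging $\lambda$ if necessary.

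In normal charts of a fixed small radius, the metric and the transition maps then have uniformly bounded derivatives of each order. We call a smooth function, or a bounded smooth vector field, \emph{tame} if its derivatives of each positive order are uniformly bounded in these charts. A diffeomorphism $g$ is \emph{tame on a set $E$} if its derivatives of each positive order, and $(Dg)^{-1}$, are uniformly bounded at the points of $E$. For a family of maps, tameness means that the bounds are common to the family. A diffeomorphism that is tame everywhere is bilipschitz.

In Sections \ref{s4} and \ref{s5} a manifold may have countably many components, at infinite distance from each other. All bounds are then required to be independent of the component.

\medskip
\noindent{\bf Three results from topology}

The first is the usual extension form of the deformation theorem \cite[Theorem 5.1]{EK}.

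\begin{Th}[Edwards--Kirby]\label{EK}
Let $P\subset O$ and $C\subset V$ be subsets of a manifold $M$ without boundary, with $P$ compact, $C$ closed and $O,V$ open. On some neighborhood of the inclusion in the space of embeddings $O\to M$ there is a continuous map $g\mapsto\hat g$, with values in the homeomorphisms of $M$ supported in a fixed compact subset of $O$, such that the inclusion goes to the identity, $\hat g=g$ on $P$, and $\hat g=\id$ on $C$ whenever $g=\id$ on $V\cap O$.
\end{Th}

Let $Z$ be a closed subset of an $m$-manifold $M$ without boundary. Call two smooth structures $\Sigma,\Sigma'$ on $M$ that agree near $Z$ \emph{equivalent rel $Z$} if for every continuous $\epsilon:M\to(0,\infty)$ there is a diffeomorphism $\kappa:(M,\Sigma)\to(M,\Sigma')$, equal to the identity near $Z$, with $d(\kappa x,x)<\epsilon(x)$ for all $x$.

\begin{Th}\label{KS}
Consider the smooth structures on $M$ that agree near $Z$ with a given one.

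(1) If $m\le3$, they are all equivalent rel $Z$.

(2) If $m\ge5$, $M$ is contractible and $Z=\emptyset$, they are all equivalent.

(3) If $m\ge5$ and $M$ is obtained from $Z$ by attaching finitely many cells, they form finitely many equivalence classes rel $Z$.
\end{Th}

Part (1) is the classical relative smoothing theorem in low dimensions \cite{Mo,Mu}. For $m\ge5$, concordance classes rel $Z$ correspond to homotopy classes of maps $(M,Z)\to(\Top/\mathrm O,*)$ \cite[Essay IV]{KS}, and concordant structures are equivalent \cite[Essay I, Theorem 4.1]{KS}. The space $\Top/\mathrm O$ is connected and has finite homotopy groups \cite[Essay V]{KS}, \cite{KM}. This gives (2) and (3).

\begin{Th}[Cerf \cite{C}]\label{Cerf}
A compactly supported diffeomorphism of $\R^3$ is joined to the identity by a compactly supported smooth isotopy.
\end{Th}

\section{Constructing the homeomorphism $F$}\label{s3}

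Let $f:H_1\to H_2$ be as in Theorem \ref{main}. In this section $c,C$ denote positive constants that may change from line to line. They, and all other bounds, depend only on $n,\lambda,L,A$.

Fix $p_1\in\partial H_1$ and put $p_2=\partial f(p_1)$. Geodesic lines of $H_i$ ending at $p_i$ are called \emph{vertical}, and $\ell_x$ is the vertical line through $x$. Let $b_i$ be a Busemann function at $p_i$, with the sign chosen so that it increases toward $p_i$. In either manifold, let $\phi_t$ be the flow of $\nabla b_i$. By \cite{HI}, $b_i$ is $C^2$ and $|\nabla^2b_i|\le\lambda$. Hence
\begin{equation}\label{e1}
d(\phi_tx,\phi_ty)\le e^{\lambda|t|}d(x,y).
\end{equation}
Also by \cite{HI}, two points of a horosphere at distance $D$ are joined in it by a path of length at most $(2/\lambda)\sinh(\lambda D/2)$, and $\phi_t$ multiplies lengths in horospheres by at most $e^{-t}$ for $t\ge0$. Sliding $y$ along $\ell_y$ to the horosphere of $x$, we get
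\begin{equation}\label{e2}
d(\phi_tx,\ell_y)\le(2/\lambda)\sinh(\lambda\,d(x,y))\,e^{-t}\qquad(t\ge0).
\end{equation}

A \emph{height function} on $H_i$ is a tame function $u$ with $du(\nabla b_i)\ge c>0$. It maps each vertical line onto $\R$ by a bilipschitz homeomorphism.

\begin{Le}\label{height}
Suppose that $\beta:H_i\to\R$ satisfies $|\beta(x)-\beta(y)|\le L\,d(x,y)+C$, and $\beta(\phi_tx)-\beta(x)\ge t/L-C$ for $t\ge0$. Then $\beta$ is at bounded distance from a height function.
\end{Le}

\begin{proof}
The function $\beta_1(x)=\inf_y(\beta(y)+L\,d(x,y))$ is $L$-Lipschitz and lies between $\beta-C$ and $\beta$. Put $T=4LC$ and
$$\beta_2(x)=\frac1T\int_0^T\beta_1(\phi_tx)\,dt.$$
This function is at bounded distance from $\beta$, and is Lipschitz by (\ref{e1}). Its derivative along the flow is $(\beta_1(\phi_Tx)-\beta_1(x))/T\ge1/(2L)$.

Take a cover by normal charts of bounded multiplicity and a subordinate tame partition of unity $(\chi_a)$. Let $v_a$ be the mollification of $\beta_2$ at scale $\epsilon$ in the $a$-th chart, and let $u=\sum\chi_av_a$. Since $\beta_2$ and $\nabla b_i$ are uniformly Lipschitz in the charts, $|v_a-\beta_2|\le C\epsilon$ and $dv_a(\nabla b_i)\ge1/(2L)-C\epsilon$. Moreover $du=\sum\chi_a\,dv_a+\sum(v_a-\beta_2)\,d\chi_a$. So $u$ is a height function for a fixed small $\epsilon$.
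\end{proof}

If $\ell\subset H_1$ is the vertical line starting at $\xi\in\partial H_1$, let $\ell'\subset H_2$ be the one starting at $\partial f(\xi)$. By stability of quasigeodesics, $f(\ell)\subset N_C(\ell')$.

We check that Lemma \ref{height} applies to $b_2\circ f$. The first hypothesis is clear. The function $\tau(t)=b_2(f(\phi_tx))$ tends to $+\infty$ with $t$ and satisfies
$$|t-s|/L-C\le|\tau(t)-\tau(s)|\le L|t-s|+A.$$
If $\tau(t)<\tau(0)$ for some $t>0$, then $|\tau(s)-\tau(0)|\le L+A$ for some $s>t$, which bounds $s$ and hence $t$. The second hypothesis follows.

We can therefore fix height functions $u_1,u_2$ with $|u_1-b_2\circ f|\le C$ and $|u_2-b_2|\le C$. Define $F(x)$ by the conditions
$$F(x)\in(\ell_x)',\qquad u_2(F(x))=u_1(x).$$
The starting point of $\ell_x$ and the value $u_i(x)$ identify $H_i$ homeomorphically with $(\partial H_i\setminus\{p_i\})\times\R$. In these coordinates $F=\partial f\times\id$, so $F$ is a homeomorphism. The point $f(x)$ is within $C$ of $(\ell_x)'$, and $|b_2(fx)-b_2(Fx)|\le C$. Thus $d(f,F)\le C$. In particular $F$ and $F^{-1}$ are quasiisometries.

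\begin{Prop}\label{unif}
$F$ is a uniform homeomorphism.
\end{Prop}

\begin{proof}
Let $0<\delta=d(x,y)<1$ and $t=-\lambda^{-1}\log\delta$. By (\ref{e1}), $d(\phi_{-t}x,\phi_{-t}y)\le1$. So $x_1=F(\phi_{-t}x)$ and $y_1=F(\phi_{-t}y)$ are within $C$ of each other. Since $u_2(Fx)-u_2(x_1)\ge ct$ and $u_2$ is Lipschitz, $Fx=\phi_s(x_1)$ with $s\ge ct$. By (\ref{e2}) there is a point $z$ on $\ell_{y_1}=\ell_{Fy}$ with $d(Fx,z)\le C\delta^c$. Finally,
$$c\,d(z,Fy)\le|u_2(z)-u_2(Fy)|\le|u_2(z)-u_2(Fx)|+|u_1(x)-u_1(y)|\le C(\delta^c+\delta).$$
Hence $F$ is uniformly continuous. We used only that $F$ is a quasiisometry preserving vertical lines and heights, so the argument applies to $F^{-1}$ too.
\end{proof}

\section{Smoothing $F$}\label{s4}

\begin{Prop}\label{smooth}
Let $F:M\to M'$ be a uniform homeomorphism between $m$-manifolds of bounded geometry. Suppose that $m\le3$, or that $m\ge5$ and the components of $M$ are contractible. Then for each $\epsilon>0$ there is a tame diffeomorphism $G:M\to M'$ with $d(F,G)\le\epsilon$.
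\end{Prop}

\noindent{\bf A colored cover}

Fix $r>0$ so small that, for each $x\in M$ and each orthonormal frame at $x$, the map $v\mapsto\exp_x(rv)$ sends $Q_7$ into the normal chart at $x$. Let $\{x_a\}$ be a maximal $r/2$-separated set, and let $c_a:Q_7\to M$ be such a map centered at $x_a$. Each set $c_a(Q_7)$ meets boundedly many others. So we can color the indices with colors $1,\dots,J$ in such a way that sets of the same color are disjoint. Choose $r>r_1>\dots>r_J>r/2$ and put
$$V_i=\bigcup_{\mathrm{color}(a)\le i}B(x_a,r_i),\qquad V_i^-=\bigcup_{\mathrm{color}(a)\le i}B(x_a,r_{i+1}).$$
Then $V_0=\emptyset$, $V_J=M$, and $V_{i+1}$ is covered by $V_i^-$ and the sets $c_a(Q_1)$ of color $i+1$.

Fix a fine cubical subdivision of $\ov Q_5$ and a small $\sigma>0$. For $a$ of color $i+1$, let $C_a$ be the union of the closed cubes that meet $c_a^{-1}(V_i^-)$, and let $O_a=N_\sigma(C_a)$. If the mesh and $\sigma$ are small enough, then for all such $a$ and all $i$,
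\begin{equation}\label{e3}
\ov Q_5\cap c_a^{-1}(V_i^-)\subset C_a\subset O_a\subset Q_6\cap c_a^{-1}(V_i).
\end{equation}
Only finitely many pairs $(C_a,O_a)$ occur.

\medskip
\noindent{\bf The local step}

\begin{Le}\label{local}
Let $m\ne4$ and $C\subset O\subset Q_6$, with $C$ a compact polyhedron and $O$ open. Let $(g_a)$ be a countable solid family of smooth embeddings $Q_6\to\R^m$ that is tame on $O$. For each $\epsilon>0$ there is a solid family of diffeomorphisms $\theta_a$ of $\R^m$, supported in $\ov Q_5$ and with $d(\theta_a,\id)\le\epsilon$, such that the family $(g_a\theta_a)$ is tame on $\ov Q_1\cup C$.
\end{Le}

\begin{proof}
We may split the family into finitely many parts and treat each separately. The family is precompact for the topology of locally uniform convergence on $Q_6$ together with locally smooth convergence on $O$. Each limit $g$ is a topological embedding whose restriction to $O$ is a smooth embedding. So we may assume that all the $g_a$ lie in a neighborhood of one such $g$, which we may choose as small as we like.

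Put $C_0=C\cap\ov Q_4$. Let $\chi$ be a smooth function with compact support in $O\cap Q_5$, equal to $1$ near $C_0$. The maps $\tau_a=\id+\chi\cdot(g_a^{-1}g-\id)$ are $C^1$-close to the identity. They form a tame family of diffeomorphisms supported in $O\cap Q_5$. The embeddings $h_a=g_a\tau_a$ are close to $g$, form a solid family that is tame on $O$, and equal $g$ on a fixed neighborhood of $C_0$.

Apply Theorem \ref{EK} to $g^{-1}h_a|_{Q_3}$. We obtain homeomorphisms $e_a$ of $\R^m$, supported in a fixed compact subset of $Q_3$, with $e_a=g^{-1}h_a$ on $\ov Q_2$ and $e_a=\id$ near $C_0$. By the continuity in that theorem, they are close to the identity and form a solid family. The homeomorphism $ge_a:Q_6\to g(Q_6)$ equals the smooth embedding $h_a$ near $\ov Q_1\cup C_0$, and equals $g$ near $Q_6\setminus Q_3$. Let $\Sigma_a$ be the pullback under $ge_a$ of the standard smooth structure. All the $\Sigma_a$ agree near
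$$Z=\ov Q_1\cup C_0\cup(Q_6\setminus Q_3).$$
By Theorem \ref{KS} they fall into finitely many classes rel $Z$. After splitting the family again, we may assume that they are all equivalent to one of them, say $\Sigma_0$.

Choose diffeomorphisms $\kappa_a:(Q_6,\Sigma_a)\to(Q_6,\Sigma_0)$ equal to the identity near $Z$. We take the numbers $d(\kappa_a,\id)$ small, and tending to zero along an enumeration of the indices, so that $(\kappa_a)$ is solid. The map
$$\Phi_a=(ge_0)\,\kappa_a\,(ge_a)^{-1}$$
is a diffeomorphism of $g(Q_6)$ for the standard structure. It is supported in $g(\ov Q_3)\subset h_a(Q_4)$, and we extend it by the identity. Put $\theta_a=\tau_a\,h_a^{-1}\Phi_ah_a$. These diffeomorphisms are supported in $\ov Q_5$. They form a solid family, and they are $\epsilon$-close to the identity if the neighborhood of $g$ and the numbers $d(\kappa_a,\id)$ were taken small enough.

Now $g_a\theta_a=\Phi_ah_a$. Near $\ov Q_1\cup C_0$ this map equals $ge_0\kappa_a=h_0$, a smooth embedding independent of $a$. Outside $\ov Q_4$ it equals $h_a$. So the family is tame on $\ov Q_1\cup C_0$ and on $C\setminus C_0$.
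\end{proof}

\noindent{\bf Proof of Proposition \ref{smooth}.}
We may assume that $\epsilon$ is small. By Theorem \ref{KS} there is a homeomorphism $\kappa$ of $M$ such that $G_0=F\kappa$ is a diffeomorphism, $d(F,G_0)\le\epsilon/2$, and $d(\kappa x,x)\to0$ as $x$ leaves compact sets. The last condition makes $\kappa$, and hence $G_0$, uniform. Construct the colored cover with $r$ so small that the $\epsilon$-neighborhood of each $F(c_a(Q_7))$ lies in the normal chart at $F(x_a)$.

Suppose that $G_i$ is a diffeomorphism that is uniform, is tame on $V_i$, and satisfies $d(F,G_i)\le\epsilon/2+i\epsilon/(2J)$. For $a$ of color $i+1$, let $g_a$ be $G_ic_a|_{Q_6}$ read in the normal chart at $F(x_a)$. This family is solid. By (\ref{e3}), we can apply Lemma \ref{local} once for each of the finitely many pairs $(C_a,O_a)$. Let $\theta$ equal $c_a\theta_ac_a^{-1}$ on these charts and the identity elsewhere, and put $G_{i+1}=G_i\theta$.

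The map $\theta$ is uniform because $(\theta_a)$ is solid. So $G_{i+1}$ is uniform, and it is within $\epsilon/(2J)$ of $G_i$ if the $\theta_a$ are close enough to the identity. It is tame on the union of the sets $c_a(\ov Q_1\cup C_a)$. By (\ref{e3}), it agrees with $G_i$ near every other point of $V_i^-$. Hence it is tame on $V_{i+1}$. Take $G=G_J$. \qed

\section{Smoothing $F$ in dimension $4$}\label{s5}

Call a smooth isotopy $(g_t)_{0\le t\le1}$ \emph{regular} if it is independent of $t$ near $0$ and near $1$, and if $Dg_t$, $(Dg_t)^{-1}$ and $\partial_tg_t$ are uniformly bounded.

\begin{Prop}\label{isotopy}
Let $M$ be a $3$-manifold of bounded geometry. There is $\delta>0$ such that every tame diffeomorphism $g$ of $M$ with $d(g,\id)\le\delta$ is joined to the identity by a regular isotopy.
\end{Prop}

It matters here that $\delta$ does not depend on the bounds for the derivatives of $g$.

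\begin{proof}
We use the colored cover of Section \ref{s4}.

\smallskip
\noindent{\bf Claim:} for $0\le i<J$ and $\eta>0$ there is $\delta\in(0,\eta)$ with the following property. If $g$ is tame, $d(g,\id)\le\delta$ and $g=\id$ on $V_i$, then there is a tame diffeomorphism $k$, supported in the union of the sets $c_a(\ov Q_4)$ of color $i+1$, with $d(k,\id)\le\eta$ and $k=g$ on $V_{i+1}$.
\smallskip

For $a$ of color $i+1$, put $g_a=c_a^{-1}gc_a$ on $Q_6$. This map is the identity on $O_a$. Theorem \ref{EK} gives a homeomorphism of $\R^3$ with compact support in $Q_4$ that equals $g_a$ on $\ov Q_3$ and the identity near $C_a$. It is a local diffeomorphism near $\ov Q_2\cup C_a\cup(\R^3\setminus Q_4)$. By Theorem \ref{KS}(1), it can be approximated by a diffeomorphism $k_a$ that agrees with it on this set. Since there are finitely many pairs $(C_a,O_a)$, the $k_a$ can be made uniformly as close to the identity as we wish by a choice of $\delta$ independent of $g$.

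The family $(k_a)$ need not be tame, so we use only finitely many of its members. As $g$ is tame, the maps $g_a|_{\ov Q_2}$ are precompact in $C^1$. Given $\mu>0$, we can therefore assign to each $a$ an index $a'$, taken from a finite set, such that $C_{a'}=C_a$ and $\|g_a-g_{a'}\|_{C^1(\ov Q_2)}<\mu$. Let $\chi$ be a smooth function with compact support in $Q_2$, equal to $1$ on $Q_1$, and put
$$\tilde k_a=k_{a'}+\chi\cdot(g_a-g_{a'}).$$
On $Q_2$ we have $k_{a'}=g_{a'}$. So, if $\mu$ is small in terms of the bounds for $g$, the derivatives $D\tilde k_a$ are uniformly invertible on $Q_2$. Elsewhere $\tilde k_a$ agrees with one of finitely many diffeomorphisms. A proper local diffeomorphism of $\R^3$ is a diffeomorphism, so $(\tilde k_a)$ is a tame family of diffeomorphisms. Each $\tilde k_a$ is supported in $\ov Q_4$, is close to the identity, equals $g_a$ on $Q_1$, and is the identity on $C_a$. By (\ref{e3}), the maps $c_a\tilde k_ac_a^{-1}$ together define the required $k$. This proves the claim.

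The diffeomorphism $k$ just constructed is regularly isotopic to the identity. Indeed, by precompactness in $C^1$, each $\tilde k_a$ is so close to a member of a finite subfamily that the linear homotopy between them consists of diffeomorphisms with uniformly invertible derivatives. To the members of the finite subfamily we apply Theorem \ref{Cerf} in $Q_5\cong\R^3$.

Finally, $k^{-1}g$ is tame, is within $2\eta$ of the identity, and is the identity on $V_{i+1}$. Choose the tolerances in the claim by descending induction on $i$, and then apply it for $i=0,\dots,J-1$. This writes $g$ as a product of $J$ diffeomorphisms, each regularly isotopic to the identity.
\end{proof}

\begin{Prop}\label{four}
If $n=4$, the map $F$ of Section \ref{s3} is at a finite distance from a bilipschitz diffeomorphism.
\end{Prop}

\begin{proof}
Let $S_i=u_i^{-1}(\Z)\subset H_i$, with the induced Riemannian metric. The function $u_i$ is tame and $|du_i|\ge c$. So in a ball of fixed radius about any of its points, $S_i$ is a single graph with uniformly bounded derivatives of each order. Thus $S_i$ is a $3$-manifold of bounded geometry, with all derivatives of curvature bounded, and its intrinsic and ambient distances are comparable on small scales. The map $F$ restricts to a uniform homeomorphism $S_1\to S_2$.

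The vector field $\zeta_i=\nabla b_i/du_i(\nabla b_i)$ is bounded and has bounded covariant derivative. Its flow $\psi^i_t$ preserves vertical lines and increases $u_i$ by $t$. Hence $F\psi^1_t=\psi^2_tF$.

Let $\eta>0$. By mollifying $\zeta_i$ and normalizing, we get a tame vector field $\tilde\zeta_i$ with $du_i(\tilde\zeta_i)=1$ and $|\tilde\zeta_i-\zeta_i|\le\eta$. Its flow $\omega^i_t$ also increases $u_i$ by $t$, and is a tame family for $|t|\le1$. By Gronwall's inequality, $d(\omega^i_t,\psi^i_t)\le C\eta$ for $|t|\le1$, with $C$ independent of $\eta$. Proposition \ref{smooth} gives a tame diffeomorphism $\Pi:S_1\to S_2$ within $\eta$ of $F|_{S_1}$. Consider the tame diffeomorphism
$$g=\Pi^{-1}\,\omega^2_{-1}\,\Pi\,\omega^1_1:S_1\to S_1.$$
As $\eta\to0$, its four factors converge uniformly to the uniformly continuous maps $F^{-1}$, $\psi^2_{-1}$, $F$, $\psi^1_1$, whose composite is the identity. The manifold $S_1$ does not depend on $\eta$. So we can fix $\eta$ for which Proposition \ref{isotopy} gives a regular isotopy with $g_0=\id$ and $g_1=g$. Define
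$$G(\omega^1_tx)=\omega^2_t\,\Pi\,g_t(x)\qquad(x\in S_1,\ 0\le t\le1).$$
Since $\omega^2_1\Pi g=\Pi\omega^1_1$, we have $G(\omega^1_ty)=\omega^2_t\Pi(y)$ for all $y\in S_1$ and all small $t$ of either sign. So $G$ is a well-defined diffeomorphism $H_1\to H_2$.

The maps $(x,t)\mapsto\omega^i_tx$ on $S_i\times[0,1]$ have bounded differentials with bounded inverses, because $\tilde\zeta_i$ is tame and $du_i(\tilde\zeta_i)=1$. The same is true of $(x,t)\mapsto(\Pi g_t(x),t)$. Hence $G$ is bilipschitz. It is within $\eta$ of the quasiisometry $F$ on $S_1$, and every point is within bounded distance of $S_1$. So $d(F,G)<\infty$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
A bilipschitz diffeomorphism at a finite distance from $f$ is given by Propositions \ref{unif} and \ref{smooth} if $n\ne4$, and by Proposition \ref{four} if $n=4$.

Suppose that no $\Lambda$ works for some $n,\lambda,L,A$. For each integer $j\ge1$, choose $f_j:H_{1,j}\to H_{2,j}$ with these constants for which $\Lambda=j$ fails. The bounds of Section \ref{s3} are independent of $j$. So Proposition \ref{smooth}, or the proof of Proposition \ref{four}, applies to the disjoint union of the corresponding maps $F_j$. This gives one constant that works for all $j$, a contradiction. \qed

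\medskip
\noindent{\bf Proof of Corollary \ref{ch}.}
The Carnot metric is bilipschitz equivalent to a visual metric, and a quasisymmetric map of a connected space is power quasisymmetric. By \cite{BS}, the given map is therefore the boundary map of a quasiisometry of $B^n_\C$. The diffeomorphism provided by Theorem \ref{main} has the same boundary map. \qed

\section{Constructing $F$ without negative curvature}\label{s6}

Let $X,Y$ be as in Theorem \ref{main2}; in particular they are contractible. By Proposition \ref{smooth}, it is enough to find a uniform homeomorphism $F$ near a given quasiisometry.

We use the standard extension property of uniformly contractible manifolds: a continuous map on a closed subset, at a finite distance from a quasiisometry $f$, extends to a continuous map at a finite distance from $f$. (Extend first to a neighborhood, and then over the skeleta of a fine triangulation.) Likewise, two continuous maps at a finite distance from $f$ are \emph{boundedly homotopic}, that is, homotopic with tracks of uniformly bounded diameter, relative to any closed set on which they agree.

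\medskip
\noindent{\bf Results from bounded surgery}

For a proper metric space $Z$, let $\mathcal C_Z$ be the category of locally finite families of finitely generated free abelian groups indexed by $Z$, with morphisms of bounded propagation. Up to equivalence it depends only on the quasiisometry class of $Z$. Let $\mathbb K$ and $\mathbb L$ be the nonconnective $K$-theory spectrum and the periodic quadratic $L$-theory spectrum of $\Z$. We write $H^{lf}_*$ for locally finite homology, and $R_t(\Gamma)$ for the Rips complex of $\Gamma$ at scale $t$. We quote three results.

\smallskip
\noindent(S1) Let $\Gamma$ be a metric space of finite asymptotic dimension in which the balls of any given radius have uniformly bounded cardinality. Then the assembly maps
$$\varinjlim_t H^{lf}_*(R_t(\Gamma);\mathbb K)\to K_*(\mathcal C_\Gamma),\qquad
\varinjlim_t H^{lf}_*(R_t(\Gamma);\mathbb L)\to L^{-\infty}_*(\mathcal C_\Gamma)$$
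are isomorphisms. See \cite{RTY} for $K$-theory and \cite{CFY,GTY} for $L$-theory.

\smallskip
\noindent(S2) Let $P\subset Y$ be a codimension zero PL submanifold, closed as a subset, with the distance of $Y$. Let $\varphi:P'\to P$ be a bounded homotopy equivalence of topological manifolds that is a homeomorphism on the boundary. It has a normal invariant $\nu(\varphi)\in[(P,\partial P),(\mathrm G/\Top,*)]$, and Poincar\'e duality embeds this set in $H_n^{lf}(P;\mathbb L)$. The assembly of $\nu(\varphi)$ in $L_n^{-\infty}(\mathcal C_P)$ is the bounded surgery obstruction of $\varphi$, and so is zero. If $P$ is enlarged and $\varphi$ is extended by a homeomorphism, the new normal invariant is the image of the old one under the inclusion. See \cite{FP} and \cite[Appendix C]{R}.

\smallskip
\noindent(S3) Suppose in addition that $P$ is \emph{boundedly simply connected over $Y$}. This means that $P$ is at finite Hausdorff distance from $Y$, and that for each $r$ the maps of $S^0$ and $S^1$ into $P$ of diameter at most $r$ are null-homotopic in uniformly bounded subsets of $P$. If $n\ge5$, $\nu(\varphi)=0$, $L^h_{n+1}(\mathcal C_Y)=0$ and $K_1(\mathcal C_Y)=0$, then $\varphi$ is boundedly homotopic rel boundary to a homeomorphism. This is the bounded surgery exact sequence combined with the bounded $s$-cobordism theorem \cite{FP}.

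\smallskip
They yield a relative form of the bounded rigidity theorem of \cite{CFY,GTY}, which is the case $W=Y$ below.

\begin{Prop}\label{rigid}
Let $\varphi:X\to Y$ be a continuous quasiisometry, and let $W\subset Y$ be a closed set such that $\varphi^{-1}(Y\setminus W)\to Y\setminus W$ is a homeomorphism. Then there are $r>0$ and a homeomorphism $h:X\to Y$ with $d(h,\varphi)<\infty$ and $h=\varphi$ on $\varphi^{-1}(Y\setminus N_r(W))$.
\end{Prop}

\begin{proof}
We may assume $W\ne\emptyset$. Triangulate $Y$ smoothly with simplices of diameter at most $1$. Choose an increasing sequence of codimension zero PL submanifolds $W_j\supset N_j(W)$, each closed in $Y$ and at finite Hausdorff distance from $W$.

Let $\Gamma$ be a separated net in $W$. Partitions of unity give maps $W_j\to R_t(\Gamma)$, and uniform contractibility of $Y$ gives maps $R_t(\Gamma)\to W_{j'}$. After the indices are increased, both composites are boundedly, hence properly, homotopic to the inclusions. So (S1) shows that assembly is an isomorphism
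\begin{equation}\label{e4}
\varinjlim_jH_*^{lf}(W_j;\mathbb L)\cong L_*^{-\infty}(\mathcal C_W).
\end{equation}
The same holds for $K$-theory, and with $Y$ in place of $W$. As $Y$ is a contractible $n$-manifold, we get $K_i(\mathcal C_Y)=K_{i-n}(\Z)=0$ for $i\le1$. By the Rothenberg sequences it follows that $L^h_{n+1}(\mathcal C_Y)=L^{-\infty}_{n+1}(\mathcal C_Y)=L_1(\Z)=0$.

Extend $\varphi^{-1}$ from $Y\setminus N_1(W)$ to a continuous quasi-inverse $\psi:Y\to X$. Then $\varphi\psi$ and $\psi\varphi$ are boundedly homotopic to the identity, relative to $Y\setminus N_1(W)$ and to its preimage respectively. For large $j$, the tracks of the remaining points lie in the interior of $W_j$ and in its preimage. Consequently, for every $P\supset W_j$ as in (S2), the restriction $\varphi_P:\varphi^{-1}(P)\to P$ is a bounded homotopy equivalence that is a homeomorphism near the boundary.

By (S2) and (\ref{e4}), the class $\nu(\varphi_{W_j})$ maps to zero in $H_n^{lf}(W_{j'};\mathbb L)$ for some $j'\ge j$. Let $P$ be the second derived neighborhood of the subcomplex formed by the $2$-skeleton of $Y$ and the closed simplices meeting $W_{j'}$. Then $\nu(\varphi_P)=0$. By uniform contractibility and cellular approximation, $P$ is boundedly simply connected over $Y$. So (S3) gives a homeomorphism $h_0:X\to Y$ at a finite distance from $\varphi$ that equals $\varphi$ outside $\varphi^{-1}(P)$.

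It remains to restore the values of $\varphi$ near the $2$-skeleton, far from $W$. We may replace $W$ by $W_{j'}$. Then $\gamma=h_0\varphi^{-1}:Y\setminus W\to Y$ is an embedding of bounded displacement, and outside $N_3(W)$ it is the identity off the derived neighborhood $T$ of the $2$-skeleton. Put $Y_s=Y\setminus N_s(W)$, and let $\Delta$ be the dual $(n-3)$-skeleton. There is a homeomorphism $\theta$ of $Y$, preserving each simplex of the barycentric subdivision, that pushes $T$ along join lines as close to the $2$-skeleton as we wish. However, $\gamma$ may move points along the $2$-skeleton, so this alone does not make $\gamma$ small. We avoid this difficulty by applying surgery to a smaller manifold than $P$, as follows.

Let $K$ be the subcomplex formed by the closed simplices meeting $W$, and let $P_0$ be its derived neighborhood, so that $\nu(\varphi_{P_0})=0$. Choose a normal cobordism $\Psi$ over $P_0\times[0,1]$, rel boundary, from $\varphi_{P_0}$ to a homeomorphism. Let $P_s$ be the derived neighborhood of the union of $K$ and the simplices of dimension at most $2$ that meet $N_s(W)$, and extend $\Psi$ over $P_s\times[0,1]$ by a product. Its surgery obstruction lies in $L^h_{n+1}(\mathcal C_W)$. We use the following local form of (S3), which is what the constructions of \cite{FP} give: \emph{if this obstruction vanishes, then $\Psi$ can be made a bounded $h$-cobordism by surgeries over a bounded neighborhood of $W$; and if the torsion of that $h$-cobordism vanishes in the Whitehead group of $\mathcal C_W$, it has a bounded product structure that is the given one outside a bounded neighborhood of $W$.} Indeed, both constructions consist of finitely many rounds of surgeries or handle moves of uniformly bounded size. In each round the moves are indexed by basis elements of objects of $\mathcal C_W$. Simple connectivity is used only to supply paths and discs of uniformly bounded size, and these exist in $P_s$ for large $s$.

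It therefore suffices to dispose of these two obstructions over $W$. By the $K$-theoretic form of (\ref{e4}), and since $K_i(\Z)=0$ for $i<0$, the negative $K$-groups of $\mathcal C_W$ vanish, $K_0(\mathcal C_W)$ is represented by free objects, and $K_1(\mathcal C_W)$ by signed bounded permutations. Thus the Whitehead group and the reduced lower $K$-groups of $\mathcal C_W$ vanish; this is the bounded Borel isomorphism theorem of \cite{GTY}. In particular the torsion vanishes, and $L^h_*(\mathcal C_W)=L^{-\infty}_*(\mathcal C_W)$. By (\ref{e4}), the surgery obstruction of $\Psi$ is then the assembly of an element of
$$H^{lf}_{n+1}(W_l;\mathbb L)=[(W_l\times[0,1],\partial),(\mathrm G/\Top,*)]$$
for some large $l$. Extend $\Psi$ by a product over $W_l\times[0,1]$ and change its normal invariant by the negative of this element. We obtain a normal cobordism with the same ends and with zero obstruction. The local form of (S3) now gives a homeomorphism $h$ at a finite distance from $\varphi$ that agrees with $\varphi$ over the complement of a bounded neighborhood of $W$.
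\end{proof}

\noindent{\bf Cutting off an embedding at large scale}

The point of the next lemma is that $s$ does not depend on the diameter of $D$.

\begin{Le}\label{cut}
For each $\rho>0$ there are $s>0$ and a compact set $K\subset X$ with the following property. Let $D\subset X\setminus K$ be compact and $C\subset X$ closed. Let $g:N_s(D)\to X$ be an embedding with $d(g,\id)\le\rho$ that is the identity on $N_s(C)\cap N_s(D)$. Then there is a homeomorphism $k$ of $X$ such that $d(k,\id)\le s$, $k=g$ on $D$, and $k=\id$ on $C\cup(X\setminus N_s(D))$.
\end{Le}

\begin{proof}
Suppose not. Then for each integer $j>\rho$ there is a counterexample $(D_j,C_j,g_j)$ with $s=10j$. Since $K$ is arbitrary, we can choose them so that the sets $N_{20j}(D_j)$ are disjoint and leave every compact set. Consider the closed sets
$$E'=\bigcup_j\ov N_{3j}(D_j),\qquad
E''=\Big(X\setminus\bigcup_jN_{6j}(D_j)\Big)\cup\bigcup_j\big(\ov N_{3j}(C_j)\cap\ov N_{6j}(D_j)\big).$$
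Define $\varphi$ on $E=E'\cup E''$ to be $g_j$ on $\ov N_{3j}(D_j)$ and the identity on $E''$. The definitions agree on $E'\cap E''$. The map $\varphi$ is injective: if $x\in\ov N_{3j}(D_j)$ and $y=g_j(x)\in E''$, then $y\in N_{4j}(D_j)\cap\ov N_{3j}(C_j)$, so $g_j(y)=y$ and $x=y$.

Extend $\varphi$ continuously to $X$ with $R=d(\varphi,\id)<\infty$. The extension is proper and of degree one, hence onto. It is therefore a homeomorphism over the complement of $W=\ov N_R(X\setminus E)$. By Proposition \ref{rigid} there are a homeomorphism $h$ of $X$ and a number $r$ such that $d(h,\id)\le r$, and $h(x)=\varphi(x)$ whenever $B(x,r)\subset E$.

Take $j>r$. Then $h=g_j$ on $D_j$. Also $h=\id$ on $C_j\cap N_{10j}(D_j)$ and on the shell $\{7j\le d(\cdot,D_j)\le10j\}$. Since $h^{\pm1}$ moves points less than $j$, it preserves $N_{8j}(D_j)$. Let $k$ equal $h$ on this set and the identity elsewhere. Then $k$ satisfies the conclusion for $(D_j,C_j,g_j)$, a contradiction.
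\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.}
Call a homeomorphism $h:X\to Y$ \emph{uniform along} $E\subset X$ if for each $\epsilon>0$ there is $\delta>0$ such that, for $x\in E$ and $x'\in X$,
$$d(x,x')<\delta\ \Rightarrow\ d(hx,hx')<\epsilon,\qquad d(hx,hx')<\delta\ \Rightarrow\ d(x,x')<\epsilon.$$
This property holds for bounded sets and passes to finite unions. Since metric spheres separate, it also holds if the restrictions of $h$ to the unit balls centered in $E$, and their inverses, have a common modulus of continuity.

Let $f:X\to Y$ be a quasiisometry, which we may take to be continuous. Proposition \ref{rigid} with $W=Y$ gives a homeomorphism $h_0$ at a finite distance from $f$. It is an $(L,A_0)$-quasiisometry for some $L\ge1$ and $A_0$. Let $q$ be the asymptotic dimension of $X$. For $i=0,\dots,q$, define in turn
$$\rho_i=30L(L+A_i),\qquad A_{i+1}=A_i+2L\sigma_i,$$
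where $\sigma_i$ and $K_i$ are the number and the compact set that Lemma \ref{cut} assigns to $\rho_i$. Put $s_{q+1}=1$ and $s_i=s_{i+1}+\sigma_i+10$.

Only now do we choose the cover. Cover $X$ by families $\mathcal U_0,\dots,\mathcal U_q$ of uniformly bounded nonempty sets, with distinct members of one family more than $3s_0$ apart. Discard the finitely many members whose $s_0$-neighborhoods meet $K_0\cup\dots\cup K_q$. Let $X_i$ be the union of the remaining members of $\mathcal U_0,\dots,\mathcal U_{i-1}$. We prove the following by induction.

\smallskip
\noindent{\bf Statement $S(i)$:} there is a homeomorphism $h_i$, at a finite distance from $f$, that is an $(L,A_i)$-quasiisometry and is uniform along $N_{s_i}(X_i)$.
\smallskip

Since $X_0=\emptyset$, $S(0)$ holds. Since $X\setminus X_{q+1}$ is bounded, $S(q+1)$ gives a uniform homeomorphism $F=h_{q+1}$, and Proposition \ref{smooth} then proves the theorem. So assume $S(i)$, and write $h=h_i$.

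For $U\in\mathcal U_i$ pick $x_U\in U$, and fix $T\ge s_0$ such that $N_{s_0}(U)\subset B(x_U,T)$ for all $U$. By Cheeger--Gromov compactness, applied to $(X,x_U)$ and $(Y,h(x_U))$, we can divide $\mathcal U_i$ into finitely many classes with the following property. Each class has model balls $B=B(x_*,4T)\subset X$ and $B'\subset Y$. For each $U$ in the class there are $2$-bilipschitz embeddings $\alpha_U:B\to X$ and $\beta_U:B'\to Y$ with $\alpha_U(x_*)=x_U$ and $h\alpha_U(B)\subset\beta_U(B')$. Note that $\alpha_U(B(x_*,2T))\supset B(x_U,T)$. The maps
$$h_U=\beta_U^{-1}h\alpha_U:B\to B'$$
satisfy $d(h_Ux,h_Uy)\le4L\,d(x,y)+2A_i$.

Fix a finite $1/2$-dense subset $\Omega$ of $B$. Let $P_U$ be the union of those closed balls of radius $1/2$ centered in $\Omega$ that meet $\alpha_U^{-1}(N_{s_i-5}(X_i)\cap N_{s_i}(U))$. Subdivide the classes finitely so that, in each class, $P_U=P$ is independent of $U$, and any two maps $h_U$ differ by at most $1$ on $\Omega$. Any two of them then differ by at most $8L+4A_i+1$ on $B$.

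Put $O=N_1(P)$. Then $\alpha_U(O)\subset N_{s_i}(X_i)$, so by $S(i)$ the maps $h_U|_O$ are uniformly equicontinuous and form a solid family. After one more finite subdivision, those in one class are as close to each other on $O$ as we wish. Choose a member $U_*$ of each class. Since $h$ is uniform along $N_{s_i}(X_i)$, the maps $h_{U_*}^{-1}h_U$ are then defined on $O$, form a solid family, and are as close to the inclusion as we wish. Theorem \ref{EK} gives a solid family of homeomorphisms $e_U$ supported in $O$, with $d(e_U,\id)\le1$ and $e_U=h_{U_*}^{-1}h_U$ on $P$. Define
$$\tilde h_U=\beta_U\,h_{U_*}\,e_U\,\alpha_U^{-1}:N_{s_i}(U)\to Y.$$
Only finitely many maps $h_{U_*}$ occur, each used on a compact subset of its domain. So the embeddings $\tilde h_U$ and their inverses have a common modulus of continuity. Moreover $\tilde h_U=h$ on $N_{s_i-5}(X_i)\cap N_{s_i}(U)$, and $d(\tilde h_U,h)\le2(12L+6A_i+1)$. Hence $g_U=h^{-1}\tilde h_U$ moves points by at most $L(24L+13A_i+2)\le\rho_i$.

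Apply Lemma \ref{cut} to $g_U$, with $D=\ov N_{s_{i+1}+1}(U)$ and $C=\ov N_{s_{i+1}+1}(X_i)$. Its hypotheses hold because $s_{i+1}+1+\sigma_i<s_i-5$ and $D\cap K_i=\emptyset$. The resulting homeomorphisms are supported in the uniformly separated sets $N_{s_i}(U)$. So they combine to a homeomorphism $k$ of $X$ with $d(k,\id)\le\sigma_i$. The map $h_{i+1}=hk$ is an $(L,A_{i+1})$-quasiisometry at a finite distance from $f$. It equals $h$ on $C$, and equals $\tilde h_U$ on each $N_{s_{i+1}+1}(U)$. It is therefore uniform along $N_{s_{i+1}}(X_{i+1})$, which proves $S(i+1)$. \qed

\section{Euclidean spaces and separated nets}\label{s7}

We use a quantitative form of Sullivan's deformation theorem \cite{Su}. It is the case of \cite[Lemma 3.9]{TV2} in which the solid family consists of the inclusion alone, and so it is valid in every dimension.

\begin{Le}\label{Sull}
Let $W\subset V\subset Q_3$ be open subsets of $\R^n$ with $\ov W\cap Q_3\subset V$, and let $\epsilon>0$. There is $\delta>0$, and for each $L\ge1$ there is $L'$, with the following property. For every locally $L$-bilipschitz embedding $h:V\to\R^n$ with $d(h,\id)\le\delta$, there is an $L'$-bilipschitz embedding $h':Q_2\to\R^n$ with $d(h',\id)\le\epsilon$ and $h'=h$ on $W\cap Q_2$.
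\end{Le}

\noindent{\bf Proof of Theorem \ref{main3}.}
Let $f$ be an $(L,A)$-quasiisometry. Color $\Z^n$ by its $J=10^n$ residue classes modulo $10$, and choose $1>r_1>\dots>r_J>1/2$. Let $V_i$ and $V_i^-$ be the unions, over all $z$ of color at most $i$, of the cubes $z+Q_{r_i}$ and $z+Q_{r_{i+1}}$ respectively. For $z$ of color $i+1$, the sets $V=(V_i-z)\cap Q_3$ and $W=(V_i^--z)\cap Q_3$ depend only on $i$. Put $\delta_J=1/(4L)$. By descending induction, choose $0<\delta_i\le\delta_{i+1}/2$ such that $2L\delta_i$ is at most the number $\delta$ of Lemma \ref{Sull} for these sets and for $\epsilon=\delta_{i+1}/(2L)$.

The map $f_s(x)=sf(x/s)$ is an $(L,sA)$-quasiisometry. If $s_j\to0$ and $z_j\in\Z^n$, a subsequence of the maps $f_{s_j}(z_j+\cdot)-f_{s_j}(z_j)$ converges locally uniformly to an $L$-bilipschitz embedding $\R^n\to\R^n$, which is necessarily onto. So we can fix $s$ such that $sA\le\delta_0$ and such that, on each cube $z+Q_3$, the map $f_s$ is within $\delta_0$ of an $L$-bilipschitz homeomorphism $g_z$ of $\R^n$.

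Suppose that $h_i:V_i\to\R^n$ is a locally $L_i$-bilipschitz embedding within $\delta_i$ of $f_s$; for $i=0$ it is the empty map. Let $z$ have color $i+1$. On $V_i\cap(z+Q_3)$ the map $g_z^{-1}h_i$ is within $2L\delta_i$ of the identity, so Lemma \ref{Sull} gives an embedding $h_z'$ of $z+Q_2$. Let $h_{i+1}$ equal $h_i$ on $V_i^-$, and $g_zh_z'$ on each $z+Q_{r_{i+1}}$. This map is well defined, is within $\delta_{i+1}$ of $f_s$, and is locally $L_{i+1}$-bilipschitz for some $L_{i+1}$. Two points with the same image are at distance at most $L(2\delta_{i+1}+sA)<1$. So either both lie in $V_i^-$, or both lie in a cube $z+Q_2$ of color $i+1$, where $h_{i+1}$ agrees with $g_zh_z'$. In either case they coincide.

The final map $h_J:\R^n\to\R^n$ is a proper embedding, hence a homeomorphism. It is locally $L_J$-bilipschitz, hence $L_J$-bilipschitz. The map $x\mapsto h_J(sx)/s$ is at a finite distance from $f$. For $n\ne4$, apply Proposition \ref{smooth} to it. \qed

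\medskip
\noindent{\bf Proof of Corollary \ref{nets}.}
Let $\Gamma\subset X$ be the net and $f:\Gamma\to Y$ the embedding. By uniform contractibility, $f$ extends to a continuous quasiisometric embedding $\varphi:X\to Y$. We recall why $\varphi$ is a quasiisometry. Triangulate $Y$ with simplices of bounded size, and let $Z$ be the union of the closed simplices meeting $\varphi(X)$. Then $\varphi:X\to Z$ has a left inverse up to proper homotopy, so $H_n^{lf}(Z;\Z)\ne0$. As $Y$ is a connected $n$-manifold, $Z=Y$.

So there is a bilipschitz homeomorphism $G:X\to Y$ at a finite distance from $\varphi$. The injection $\iota=G^{-1}f:\Gamma\to X$ has bounded displacement and separated image $\Gamma'$. It suffices to extend $\iota$ to a bilipschitz homeomorphism of $X$; compare \cite{DK2}.

First move the points of $\Gamma$ by a bilipschitz homeomorphism supported in small disjoint balls about them. In this way we may assume that $\Gamma\cap\Gamma'=\emptyset$ and that $\Gamma\cup\Gamma'$ is $4\sigma$-separated, for some small $\sigma>0$. Spheres of radius $\sigma$ are connected, since $n\ge2$. So each $a\in\Gamma$ is joined to $\iota(a)$ by a path of uniformly bounded length that stays at distance at least $\sigma$ from all other points of $\Gamma\cup\Gamma'$. Push $a$ along this path in boundedly many steps, each supported in a ball of radius $\sigma/2$. This gives uniformly bilipschitz homeomorphisms $\theta_a$, supported in balls of a fixed radius about $a$, such that $\theta_a(a)=\iota(a)$ and $\theta_a$ fixes $b$ and $\iota(b)$ for all $b\in\Gamma\setminus\{a\}$.

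Color $\Gamma$ with finitely many colors so that supports of the same color are disjoint. The $\theta_a$ of one color combine to a bilipschitz homeomorphism. The composite of these finitely many homeomorphisms extends $\iota$. \qed

\section{Open questions}\label{s8}

The first two questions in \cite[Section 7]{X} concern all Hadamard manifolds of dimension $\ne4$ with curvature bounded below. We have answered them for pinched negative curvature, for Euclidean spaces, and for finite asymptotic dimension when $n\ge5$. We have not answered them in full generality.

\begin{question}
For Hadamard manifolds with curvature bounded below, can the hypothesis on asymptotic dimension be dropped from Theorem \ref{main2}? Does Theorem \ref{main2} hold for $n\le3$?
\end{question}

The argument of Section \ref{s5} needs a product structure that is respected by $F$. We do not have one for $\R^4$.

\begin{question}
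Is every quasiisometry of $\R^4$ at a finite distance from a bilipschitz diffeomorphism?
\end{question}

\end{document}
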